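\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\X{\underline{X}}
\def\z{\mathcal{Z}}
\def\I{\mathcal{I}}
\def\pp{\mathfrak{p}}
\def\fa{\mathfrak{a}}

\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem*{citethm}{Theorem}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title[On the truncated moment problem and the Nullstellensatz]
{On the truncated moment problem and \\ a Nullstellensatz of linear order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_1,\ldots,f_m$ be real polynomials of degree at most $d$ in $n$
variables, with complex zero set $V$. Let $L$ be a linear functional on the
polynomials of degree at most $2t$ which is nonnegative on squares and
vanishes on every $f_i^2$. We show that $L(g^2)=0$ whenever $g$ vanishes on
$V$ and $t>\deg g+nd$. Nothing is assumed about dimension, singularities or
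zeros at infinity, and the bound is linear although the degrees in Hilbert's
Nullstellensatz are exponential. The result follows from a structure theorem:
after multiplication by a sum of squares of degree at most $2nd$, the
functional lives on a single irreducible variety. We also solve the truncated
moment problem at order $nd+1$ when $V$ is finite, and prove a real
Nullstellensatz of order $\deg g+5nd$ when $V$ is a curve. The main tool is
the Frobenius map.
\end{abstract}

\maketitle

\section{Introduction}

The \textit{truncated $K$-moment problem} asks whether a linear functional,
given only on the polynomials of degree at most $2t$, is integration against
a measure on a set $K\subseteq\RR^n$. One tests the functional on squares and
on the defining relations of $K$. The basic quantitative question is how
large the \textit{order} $t$ must be for this test to reflect the geometry of
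$K$.

Without truncation, the test is decisive for compact basic closed sets, by the
theorem of K. Schm\"udgen \cite{sch}. J. Cimpri\v c, M. Marshall and
T. Netzer \cite{cmn} extended this to localizations of the polynomial algebra,
where the test recovers the part of $K$ that avoids the poles. These theorems
say nothing about the order. For finite varieties, M. Laurent \cite{lau} and
J. B. Lasserre, M. Laurent and P. Rostalski \cite{llr} showed that some finite
order suffices; see also \cite{bm}. Z. Hua and Z. Qu \cite{hq} obtained an
order linear in $nd$ for equations of degree $d$ in $n$ variables, provided
$n$ of the equations have no common complex zero at infinity. In general one
can pass through algebraic certificates, but the degrees in the
Nullstellensatz are as large as $d^n$ \cite{kol}, and the bound of
\cite{lpr} for the real Nullstellensatz is a tower of exponentials. Even with
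sums of squares allowed, refuting a system without complex solutions can
require exponential degree \cite{gv}. We show that positive functionals do
not suffer from this growth.

We fix some notation. For a field $k$ and $\X=(X_1,\ldots,X_n)$, let
$k[\X]_t$ be the space of polynomials of degree at most $t$. A
\textit{positive functional of order $t$} is a linear map
$L\colon\RR[\X]_{2t}\to\RR$ with $L(h^2)\ge0$ for all $h\in\RR[\X]_t$. We write
$\z(\cdot)$ for sets of \textit{complex} zeros and $\I(Z)$ for the vanishing
ideal of a variety $Z$.

The following statement collects what we prove.

\begin{citethm}
Let $f_1,\ldots,f_m\in\RR[\X]_d$, $d\ge1$, and $V=\z(f_1,\ldots,f_m)$. Let $L$
be a positive functional of order $t$ with $L(f_i^2)=0$ for all $i$, and let
$g\in\RR[\X]$.
\begin{enumerate}
\item If $L(1)>0$ and $t\ge(n+2)d$, there are an irreducible variety
$Z\subseteq V$ and a sum of squares $s$ of degree at most $2nd$ such that, for
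$h\in\RR[\X]_d$,
\[
L(sh^2)=0 \iff h \text{ vanishes on } Z .
\]
\item If $g$ vanishes on $V$ and $t>\deg g+nd$, then $L(g^2)=0$.
\item If $V$ is finite and $t>nd$, then $L$ is represented on
$\RR[\X]_{2t-1}$ by a positive measure on $V\cap\RR^n$.
\item If $g$ vanishes on $V\cap\RR^n$ and on all components of $V$ of
dimension at least two, and $t\ge\deg g+5nd$, then $L(g^2)=0$.
\end{enumerate}
\end{citethm}

These are Corollaries \ref{prime} and \ref{null} and Theorems \ref{finite} and
\ref{curves}. All four come from one structure theorem, Theorem \ref{main}.
In (3), the least possible order is at least $n(d-1)$, so our bound is sharp
up to an additive $n+1$. Assertion (4) is a real Nullstellensatz for every
system whose components of dimension at least two have Zariski dense real
points. We have not been able to remove this last restriction.

The proof of the structure theorem takes place in characteristic $p$. There,
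passing to $q$-th powers multiplies the available degree by $q$, and any
certificate whose degree is independent of $q$ becomes affordable. This way of
thinking comes from tight closure \cite{hh}. The degree estimate for Frobenius
roots that we use appears in \cite{bms}, and the chain of multiplier ideals in
\cite{elsv} suggested the argument. Multiplying a positive functional by a sum
of squares is known as reweighting, see \cite{bks}.

\section{Positive functionals and their kernels}

\subsection*{Definition}
Let $L$ be a positive functional of order $t$, extended $\CC$-linearly to
$\CC[\X]_{2t}$. For $h\in\CC[\X]$, let $\bar h$ be the polynomial with
conjugate coefficients and put $|h|^2=h\bar h$. This is a sum of two real
squares. The \textit{kernel} of $L$ is
\[
N(L)=\{h\in\CC[\X]_t \mid L(|h|^2)=0\}.
\]
It is the kernel of the moment matrix of $L$.
\medskip

We will use two standard facts.
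\begin{enumerate}
\item[(P1)] $N(L)$ is a subspace, and $L(hu)=0$ for all $h\in N(L)$ and
$u\in\CC[\X]_t$.
\item[(P2)] If $h\in N(L)$ and $\deg(uh)\le t-1$, then $uh\in N(L)$.
\end{enumerate}
The first is the Cauchy--Schwarz inequality. For the second it is enough to
take $u=X_i$, and then $L(|X_ih|^2)=L(h\cdot X_i^2\bar h)=0$ by (P1).

\medskip

Here is the structure theorem. The polynomial $g$ plays the role of a
denominator: the variety $Z$ is found outside its zero set.

\begin{thm}\label{main}
Let $1\le d_1\le\ldots\le d_n$ be integers and $\sigma_c=d_1+\cdots+d_c$. Let
$L$ be a positive functional of order $t$ and $g\in\RR[\X]$, with
$t>\deg g+\sigma_n$ and $L(g^2)>0$. Then there are an irreducible variety
$Z\subseteq\CC^n$, of codimension $c$ say, and a sum of squares
$s\in\RR[\X]_{2\sigma_c}$ with $L(g^2s)>0$, such that:
\begin{enumerate}
\item $g\notin\I(Z)$, and every $f\in N(L)$ of degree at most $d_1$ lies in
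$\I(Z)$.
\item $L(g^2sh)=0$ for every $h\in\I(Z)$ with $\deg h\le t-\deg g-\sigma_c$.
\item If $c<n$, then $L(g^2s|h|^2)>0$ for every
$h\in\CC[\X]_{d_{c+1}}\setminus\I(Z)$.
\item If $c=n$, then $Z=\{z\}$ with $z\in\RR^n$, and there is
$v\in\CC[\X]_{\deg g+\sigma_n}$ with $v(z)\ne0$, $L(v)\ne0$ and
\[
L(uv)=u(z)L(v)\quad\text{for all } u\in\CC[\X]_t .
\]
\end{enumerate}
\end{thm}

Section \ref{proof} contains the proof. We apply the theorem to the truncated
moment problem in Section \ref{moment} and to real zeros in Section
\ref{real}. Two consequences are immediate. In both, and in the rest of the
paper, $f_1,\ldots,f_m\in\RR[\X]_d$ with $d\ge1$, and $V=\z(f_1,\ldots,f_m)$.

\begin{cor}\label{prime}
Let $L$ be positive of order $t\ge(n+2)d$, with $L(1)>0$ and all
$f_i\in N(L)$. Then there are an irreducible $Z\subseteq V$ and a sum of
squares $s\in\RR[\X]_{2nd}$ such that
\[
\{h\in\CC[\X]_d\mid L(s|h|^2)=0\}=\I(Z)\cap\CC[\X]_d .
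\]
\end{cor}

\begin{proof}
Apply Theorem \ref{main} with $g=1$ and all $d_j=d$. Then $Z\subseteq V$ by
(1), and (2) applied to $|h|^2$ gives the inclusion $\supseteq$. If $c<n$, the
other inclusion is (3). If $Z=\{z\}$, then $z$ is real and (2) gives
$L(s|h|^2)=|h(z)|^2L(s)$.
\end{proof}

\begin{cor}[Nullstellensatz]\label{null}
Let $g\in\RR[\X]$ vanish on $V$. If $L$ is positive of order $t>\deg g+nd$ and
all $f_i\in N(L)$, then $g\in N(L)$.
\end{cor}

\begin{proof}
Otherwise Theorem \ref{main}(1), with all $d_j=d$, gives a variety
$Z\subseteq V$ on which $g$ does not vanish identically.
\end{proof}

\begin{remark}
For $V=\emptyset$ and $g=1$, Corollary \ref{null} says that the moment
relaxation of order $nd+1$ is infeasible. Linear growth in $n$ is necessary.
For odd $n\ge5$, the inconsistent system $X_i^2=X_i$, $\sum X_i=n/2$ has a
feasible relaxation of order $(n-1)/2$, see \cite{gri}. There is no conflict
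with the exponential lower bound of \cite{gv}, because infeasibility only
places $-1$ in the \textit{closure} of the cone of certificates of the given
degree.
\end{remark}

\section{The proof of Theorem \ref{main}}
\label{proof}

Most of the proof does not involve positivity. Let $k$ be a field. A subspace
$N\subseteq k[\X]_D$ is a \textit{$D$-ideal} if $h\in N$ and $\deg(uh)\le D$
imply $uh\in N$. We write $k[\X]_e\cdot N$ for the span of all products $r\nu$
with $r\in k[\X]_e$ and $\nu\in N$. We will show that a proper $D$-ideal has
something like an associated prime, with witnesses of linear degree.

We need the following uniform bounds, see \cite{ds}. Given $n$ and $\delta$,
there is a number $\beta=\beta(n,\delta)$, independent of $k$, such that every
ideal $\fa=(P_1,\ldots,P_l)$ of $k[\X]$ with $\deg P_i\le\delta$ satisfies:
\begin{enumerate}
\item[(U1)] Every $h\in\fa$ of degree at most $\delta$ is a sum $\sum a_iP_i$
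with $\deg a_i\le\beta$.
\item[(U2)] $\fa$ has at most $\beta$ minimal primes, each is generated in
degree at most $\beta$, and $(\sqrt{\fa})^{\beta}\subseteq\fa$.
\end{enumerate}
The size of $\beta$ will not matter. These bounds produce an associated prime
as soon as there is a large reserve of degree.

\begin{lemma}\label{assoc}
Given $n$ and $\delta$, there is $\gamma=\gamma(n,\delta)$ with the following
property. Let $M$ be a $\Delta$-ideal, and let $b\notin M$ be a polynomial
with $\deg b+\gamma\le\Delta$. Let $\fa=(P_1,\ldots,P_l)$, where
$\deg P_i\le\delta$ and $P_ib\in M$ for all $i$. Then there are a minimal prime
$\pp=(Q_1,\ldots,Q_r)$ of $\fa$ and a polynomial $u$, with
$\deg u,\deg Q_j\le\gamma$, such that $ub\notin M$ and $Q_jub\in M$ for all
$j$.
\end{lemma}

\begin{proof}
List the minimal primes of $\fa$ as $\pp_1,\ldots,\pp_w$, repeating each one
$\beta$ times. By (U2), $w\le\beta^2$ and $\pp_1\cdots\pp_w\subseteq\fa$. Fix
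generators of degree at most $\beta$ for each $\pp_i$. Call $u$ a $j$-product
if it is a product of one generator from each of $\pp_1,\ldots,\pp_j$.

A $w$-product $u$ lies in $\fa$ and has degree at most $\beta^3$. By (U1),
with $\delta$ replaced by $\max(\delta,\beta^3)$, we have $u=\sum a_iP_i$ with
$\deg a_i$ bounded in terms of $n$ and $\delta$. For suitable $\gamma$ it
follows that $ub=\sum a_i(P_ib)\in M$. The $0$-product $1$ satisfies
$1\cdot b\notin M$. So there is a largest $j$ such that $ub\notin M$ for some
$j$-product $u$, and $j<w$. Take this $u$ and $\pp=\pp_{j+1}$.
\end{proof}

The Frobenius map creates the reserve. Let $k$ be algebraically closed of
characteristic $p>0$, and let $q$ be a power of $p$. Every $h\in k[\X]$ has a
unique expansion
\[
h=\sum_{\alpha\in\{0,\ldots,q-1\}^n}h_\alpha^q\,\X^\alpha .
\]
We call the $h_\alpha$ the \textit{components} of $h$. They are additive in
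$h$, and $(u^qh)_\alpha=uh_\alpha$. Different summands have no monomial in
common, so
\begin{equation}\label{deg}
q\deg h_\alpha+|\alpha|\le\deg h .
\end{equation}

\begin{lemma}\label{frob}
Let $N$ be a $\sigma$-ideal and $\Delta=q(\sigma+1)-1$. Let $M$ be the set of
all $h\in k[\X]_\Delta$ whose components lie in $N$. If $h\in M$, $e\ge0$ and
$\deg(uh)<q(\sigma+e+1)$, then all components of $uh$ lie in $k[\X]_e\cdot N$.
In particular, $M$ is a $\Delta$-ideal.
\end{lemma}

\begin{proof}
Every scalar is a $q$-th power. So $M$ is a subspace, and we may assume that
$u=\X^\lambda$ is a monomial. For each $\alpha$ write
$\lambda+\alpha=q\mu+\alpha'$ with $\alpha'\in\{0,\ldots,q-1\}^n$. Then
\[
\X^\lambda h_\alpha^q\X^\alpha=(\X^\mu h_\alpha)^q\X^{\alpha'},
\]
so the components of $uh$ are the polynomials $\X^\mu h_\alpha$. By
(\ref{deg}) they have degree at most $\sigma+e$. As $\deg h_\alpha\le\sigma$,
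we can factor each nonzero one as $\X^{\mu'}\cdot\X^{\mu''}h_\alpha$ with
$|\mu'|\le e$ and $\deg(\X^{\mu''}h_\alpha)\le\sigma$. The second factor lies
in $N$. The last assertion is the case $e=0$.
\end{proof}

The next lemma is the algebraic form of Theorem \ref{main}.

\begin{lemma}\label{key}
Let $k$ be algebraically closed, let $d_j$ and $\sigma_c$ be as in Theorem
\ref{main}, put $\sigma=\sigma_n$, and let $e\ge0$. Let $N$ be a
$\sigma$-ideal with $1\notin N$. Then there are an irreducible variety
$Z\subseteq k^n$, of codimension $c$ say, and a finite set
$W\subseteq k[\X]_{\sigma_c}$ with $W\not\subseteq N$, such that:
\begin{enumerate}
\item[(a)] $hW\subseteq k[\X]_{\deg h}\cdot N$ for every nonzero $h\in\I(Z)$
with $\deg h\le e$.
\item[(b)] If $c<n$, $\deg h\le d_{c+1}$ and $hW\subseteq N$, then
$h\in\I(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $k$ has characteristic $p>0$. Below, $O(1)$ stands for
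finitely many bounds which depend only on $n$, $e$ and the $d_j$, and not on
$k$, $N$ or $q$. Choose a power $q$ of $p$ larger than all of them. Let
$\Delta$ and $M$ be as in Lemma \ref{frob}. Then $1\notin M$, and every degree
of the form $q\sigma+O(1)$ is at most $\Delta$.

For $c=0,1,\ldots$ we construct a prime ideal $\pp_c$ of height $c$, with
generators of degree $O(1)$, and a polynomial $b_c$ such that
\begin{equation}\label{ind}
\deg b_c\le q\sigma_c+O(1),\qquad b_c\notin M,\qquad Qb_c\in M
\end{equation}
for each of the generators $Q$ of $\pp_c$. Start with $\pp_0=(0)$ and $b_0=1$.

Given $\pp_c$ and $b_c$, let $Z$ be the zero set of $\pp_c$ and $W$ the set of
components of $b_c$. By (\ref{deg}) we have $W\subseteq k[\X]_{\sigma_c}$.
Since $\deg b_c\le\Delta$ and $b_c\notin M$, we have $W\not\subseteq N$. If
(b) holds for $Z$ and $W$, we stop. This happens at $c=n$ at the latest.

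Otherwise there is $h\notin\pp_c$ with $\deg h\le d_{c+1}$ and
$hW\subseteq N$. The polynomial $h^qb_c$ has degree at most
$q\sigma_{c+1}+O(1)$, and its set of components is $hW$. So $h^qb_c\in M$.
Hence there is $0\le j<q$ such that
\[
b=h^jb_c\notin M,\qquad hb\in M .
\]
As $M$ is a $\Delta$-ideal, also $Qb=h^j(Qb_c)\in M$ for every generator $Q$
of $\pp_c$. The ideal $\fa=\pp_c+(h)$ is generated in degree $O(1)$, and
$\deg b\le q\sigma_{c+1}+O(1)$. So Lemma \ref{assoc} applies. It gives a
minimal prime $\pp_{c+1}$ of $\fa$ and a polynomial $b_{c+1}=ub$ satisfying
(\ref{ind}). By the principal ideal theorem, $\pp_{c+1}$ has height $c+1$.

We check (a) at the final value of $c$. Let $0\ne h\in\pp_c$ have degree at
most $e$. By (U1), $h=\sum a_iQ_i$, where the $Q_i$ are the generators of
$\pp_c$ and $\deg a_i=O(1)$. Then
\[
h^qb_c=\sum_i (h^{q-1}a_i)(Q_ib_c).
\]
Here $Q_ib_c\in M$, and every summand has degree at most
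$q(\sigma+\deg h)+O(1)$. By Lemma \ref{frob}, the components of $h^qb_c$ lie
in $k[\X]_{\deg h}\cdot N$. These components form the set $hW$, so (a) holds.

We now pass to characteristic zero. We have proved the lemma in every positive
characteristic, with $Z$ defined by polynomials of degree at most a constant
$C$ which depends only on $n$, $e$ and the $d_j$. We may replace $W$ by a
basis of its span, and the same goes for $N$ and for the equations of $Z$.
Then all the data are tuples of field elements of bounded length.
Irreducibility and dimension of $Z$ are first order conditions on these
tuples, uniformly over all algebraically closed fields, see \cite{ds}. So are
(a), (b) and the conditions on $N$ and $W$. Thus, for fixed $n$, $e$, $d_j$ and
$C$, the assertion is one sentence in the language of rings. It holds in all
algebraically closed fields of positive characteristic. By the Lefschetz
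principle it holds in those of characteristic zero.
\end{proof}

Positivity enters in the last step.

\begin{proof}[Proof of Theorem \ref{main}]
Put $\sigma=\sigma_n$ and
\[
N=\{\nu\in\CC[\X]_\sigma\mid g\nu\in N(L)\}.
\]
Since $\deg g+\sigma\le t-1$, this is a $\sigma$-ideal by (P2). It does not
contain $1$. Take $Z$ and $W$ from Lemma \ref{key}, with $e=t$, and set
$s=\sum_{w\in W}|w|^2$. Then $L(g^2s)>0$ because $W\not\subseteq N$.

Let $0\ne h\in\I(Z)$ with $\deg h\le t$, and let $w\in W$. By (a), $ghw$ is a
sum of products $g\nu\cdot r$ with $g\nu\in N(L)$ and $\deg r\le\deg h$. So
(P1) gives
\begin{equation}\label{orth}
L(ghw\cdot u)=0\qquad\text{whenever }\deg u\le t-\deg h .
\end{equation}
Taking $u=g\bar w$ and summing over $w$ proves (2). If $g$ belonged to
$\I(Z)$, then $h=g$ and $u=\bar w$ would give $L(g^2s)=0$. So $g\notin\I(Z)$.

Suppose $c<n$. If $\deg h\le d_{c+1}$ and $L(g^2s|h|^2)=0$, then
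$hW\subseteq N$, and $h\in\I(Z)$ by (b). This is (3). If $f\in N(L)$ and
$\deg f\le d_1$, then $fW\subseteq N$ by (P2), so again $f\in\I(Z)$. This
completes (1) in this case.

Suppose $c=n$, so that $Z=\{z\}$. Choose $w\in W\setminus N$ and put $v=gw$.
Any $u\in\CC[\X]_t$ can be written as $u(z)+\sum(X_i-z_i)u_i$ with
$\deg u_i\le t-1$. So (\ref{orth}), with $h=X_i-z_i$, yields
\[
L(uv)=u(z)L(v).
\]
For $u=\bar v$ this reads $0<L(|v|^2)=\bar v(z)L(v)$, so $L(v)\ne0$ and
$\bar v(z)\ne0$. For $u=X_i\bar v$ it gives $L(X_i|v|^2)=z_iL(|v|^2)$, so $z$
is real, and hence $v(z)\ne0$. This is (4). Finally, if $f\in N(L)$, then
$0=L(fv)=f(z)L(v)$, which completes (1).
\end{proof}

\section{Truncated moment problems}
\label{moment}

In this section we split off atoms one at a time. No order is lost in doing
so, which matters because there can be $d^n$ of them.

\begin{thm}\label{finite}
Let $g\in\RR[\X]$ be such that $V\setminus\z(g)$ is finite. Let $L$ be
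positive of order $t>\deg g+nd$, with all $f_i\in N(L)$. Then
\[
L(h)=\int h\,d\mu+L_0(h)\qquad\text{for all }h\in\RR[\X]_{2t},
\]
where $\mu$ is a positive measure on $(V\cap\RR^n)\setminus\z(g)$, and $L_0$
is positive of order $t$ with $L_0(g^2)=0$. Every real function on the support
of $\mu$ is the restriction of a polynomial of degree at most $\deg g+nd$.

If $V$ is finite and $g=1$, then $L_0$ vanishes on $\RR[\X]_{2t-1}$.
\end{thm}

\begin{proof}
If $L(g^2)=0$, take $\mu=0$. Otherwise apply Theorem \ref{main} with all
$d_j=d$. By (1), $Z\setminus\z(g)$ is a finite dense subset of $Z$. So
$Z=\{z\}$, and $z\in(V\cap\RR^n)\setminus\z(g)$. Let $v$ be as in (4), and put
\[
a=\frac{|L(v)|^2}{L(|v|^2)}>0,\qquad L'(h)=L(h)-a\,h(z).
\]
Note that $L(|v|^2)=|v(z)|\,|L(v)|>0$ by (4). For $u\in\CC[\X]_t$, (4) and the
Cauchy--Schwarz inequality give
\[
|u(z)|^2|L(v)|^2=|L(uv)|^2\le L(|u|^2)\,L(|v|^2),
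\]
with equality for $u=\bar v$. So $L'$ is positive of order $t$, and $N(L')$
contains both $N(L)$ and $v$. Moreover every element of $N(L)$ vanishes at
$z$.

The functional $L'$ satisfies the hypotheses of the theorem and has a strictly
larger kernel. So we can repeat the construction, and after finitely many
steps we reach a functional $L_0$ with $L_0(g^2)=0$. Let $z_1,\ldots,z_r$ and
$v_1,\ldots,v_r$ be the points and polynomials obtained. Then $v_i(z_i)\ne0$.
Also $v_i(z_j)=0$ for $j>i$, since $v_i$ lies in all later kernels. So the
matrix $(v_i(z_j))$ is invertible, and taking real parts gives the
interpolation property.

If $L_0(1)=0$, then $\CC[\X]_{t-1}\subseteq N(L_0)$ by (P2). So $L_0$ vanishes
on $\RR[\X]_{2t-1}$ by (P1).
\end{proof}

\begin{remark}
Theorem \ref{finite} can be read as a truncated rational moment problem in the
spirit of \cite{cmn}. Put $\Lambda(h/g^2)=L(h)$. By (P1), $L_0(gu)=0$ for
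$u\in\RR[\X]_t$. Hence $\Lambda(u/g)=\int(u/g)\,g^2d\mu$, and the measure
$g^2\mu$ avoids the poles. The variety $V$ may have components of any
dimension inside $\z(g)$.
\end{remark}

We now add inequalities. Let $g_1,\ldots,g_l\in\RR[\X]$ and
\[
K=\{x\in V\cap\RR^n\mid g_1(x)\ge0,\ldots,g_l(x)\ge0\}.
\]
Let $T_{2t}$ be the cone of all polynomials $s_0+\sum s_jg_j+\sum u_if_i$,
where the $s_j$ are sums of squares, $u_i\in\RR[\X]$, and every summand has
degree at most $2t$. Put $p=1+\sum X_i^2$.

\begin{cor}\label{kmom}
Suppose that $V$ is finite, $t>nd$, and $2t>2nd+\deg g_j$ for all $j$.
\begin{enumerate}
\item Every linear functional $L$ on $\RR[\X]_{2t}$ with $L(T_{2t})\ge0$ is
represented on $\RR[\X]_{2t-1}$ by a positive measure on $K$.
\item If $f\in\RR[\X]_{2t-1}$ is nonnegative on $K$, then
$f+\epsilon p^t\in T_{2t}$ for every $\epsilon>0$.
\item If moreover $g_1=\rho-\sum X_i^2$ with $\rho\ge0$, then
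$f+\epsilon\in T_{2t}$ for every $\epsilon>0$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Apply Theorem \ref{finite} with $g=1$. Let $z$ be an atom of $\mu$, and
choose $u\in\RR[\X]_{nd}$ equal to $1$ at $z$ and to $0$ at the other atoms.
Then $0\le L(u^2g_j)=\mu(\{z\})g_j(z)$. So $z\in K$.

(2) By (1) and the separation theorem, $f$ lies in the closure of $T_{2t}$.
The polynomial $p^t$ has a positive definite diagonal Gram matrix, so it is an
interior point of $T_{2t}$ in $\RR[\X]_{2t}$. The claim follows by convexity.

(3) We have
$(1+\rho)^t-p^t=g_1\sum_{j<t}(1+\rho)^{t-1-j}p^j\in T_{2t}$. Now use (2).
\end{proof}

So the moment relaxation of order $t$ is exact for every objective of degree
less than $2t$, whatever the behaviour of the equations at infinity.

\subsection*{Example}
The following construction, of the Cayley--Bacharach type used in \cite{ble},
shows that the order cannot be lowered much. Let
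$f_i=\prod_{j=0}^{d-1}(X_i-j)$ for $i=1,\ldots,n$, so that
$V=\{0,\ldots,d-1\}^n$. Let $t=n(d-1)-1$, and assume $t\ge d\ge2$. Taking
$d-1$ differences in every variable annihilates $\RR[\X]_t$. So on
$\RR[\X]_t$, evaluation at $0$ is a linear combination of the other
evaluations on $V$. Hence, for large $C$,
\[
L(h)=C\sum_{0\ne z\in V}h(z)-h(0)
\]
is positive of order $t$, and it vanishes on all multiples of the $f_i$. The
indicator function of $0$ on $V$ is given by a polynomial of degree
$n(d-1)\le2t-1$, and $L$ is negative on it. So no positive measure on $V$
represents $L$ on $\RR[\X]_{2t-1}$.

\section{Extension to real zeros}
\label{real}

Corollary \ref{null} concerns complex zeros. For real zeros, Theorem
\ref{main} leaves one case to exclude: a positive definite functional on an
irreducible variety whose real points are not dense. We exclude it for curves
by a quadrature argument. Related degree bounds, in terms of the degree, genus
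and Hilbert function of a given curve, are proved in \cite{bsv}.

We use the following case of a theorem of Chardin and Philippon
\cite[Corollaire 3]{cp}.
\begin{enumerate}
\item[(H)] Let $Y\subseteq\mathbb{P}^n_\CC$ be a reduced curve of degree
$\delta$ which is a union of irreducible components of the zero set of some
forms of degree at most $d$. Put $\kappa=(n-1)(d-1)$. Then the Hilbert function
of $Y$ satisfies $H_Y(r)\ge\delta(r-\kappa+1)$ for $r>\kappa$.
\end{enumerate}

\begin{lemma}\label{quad}
Let $Z\subseteq\CC^n$ be an irreducible curve with finitely many real points.
Let $Y$ be the union of $Z$ and its complex conjugate, and let $\delta$ be the
degree of $Y$. Write $A_j$ for the space of restrictions of $\RR[\X]_j$ to
$Y$. If $r\ge1$ and some linear functional $\lambda$ on $A_{2r}$ satisfies
$\lambda(a^2)>0$ for all $0\ne a\in A_r$, then
\[
2\dim A_r\le\delta(r+1).
\]
\end{lemma}

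\begin{proof}
Let $C$ be the normalization of the projective closure of $Y$. It is a smooth
projective curve over $\RR$, irreducible over $\RR$. It has no real point,
since a smooth curve with one real point has infinitely many. Put
$H_j=H^0(C,\mathcal{O}(j))$. Homogenization embeds $A_j$ into $H_j$. Extend
$\lambda$ linearly to $H_{2r}$.

Multiplication by $X_0^2$ embeds $H_{r-1}$ into $H_{r+1}$. The image is a
proper subspace, because $\mathcal{O}(r+1)$ has no base points. So
$\dim H_{r+1}>\dim H_{r-1}$, and there is $0\ne v\in H_{r+1}$ with
$\lambda(vH_{r-1})=0$. The zero scheme of $v$ is the spectrum of an
$\RR$-algebra $B$ of dimension $\delta(r+1)$. Trivialize $\mathcal{O}(1)$ on
it. The restriction map $H_{2r}\to B$ has kernel $vH_{r-1}$, so $\lambda$ is
induced by a linear functional $\lambda'$ on $B$.

The form $b\mapsto\lambda'(b^2)$ pulls back to a positive definite form on
$A_r$. So $A_r$ maps injectively onto a positive definite subspace $P$ of $B$.
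All residue fields of $B$ equal $\CC$, so by Hensel's lemma there is
$\iota\in B$ with $\iota^2=-1$. Then $\iota P$ is negative definite, and
$2\dim P\le\dim B$.
\end{proof}

\begin{thm}[Real Nullstellensatz]\label{curves}
Let $g\in\RR[\X]$ vanish on $V\cap\RR^n$ and on every irreducible component of
$V$ of dimension at least two. If $L$ is positive of order
$t\ge\deg g+5nd$ and all $f_i\in N(L)$, then $g\in N(L)$.
\end{thm}

\begin{proof}
Suppose $L(g^2)>0$. Put $r=2nd$ and apply Theorem \ref{main} with
$d_1=\ldots=d_{n-1}=d$ and $d_n=r$. This is possible since $\sigma_n<3nd$. By
(1), $Z$ lies in $V$ but not in $\z(g)$. So every component of $V$ containing
$Z$ has dimension at most one. By (4), $Z$ is not a point, as $g$ vanishes on
$V\cap\RR^n$. Hence $Z$ is a one-dimensional component of $V$. Its real points
lie in the finite set $Z\cap\z(g)$.

Let $Y$, $\delta$ and $A_j$ be as in Lemma \ref{quad}. A real polynomial
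vanishes on $Y$ if and only if it vanishes on $Z$. Since
$2r\le t-\deg g-(n-1)d$, part (2) of Theorem \ref{main} shows that
$h\mapsto L(g^2sh)$ induces a functional on $A_{2r}$. By (3), it is strictly
positive on the squares of nonzero elements of $A_r$.

The projective closure of $Y$ is a union of components of the zero set of the
homogenized $f_i$, and its Hilbert function at $r$ is $\dim A_r$. So (H) and
Lemma \ref{quad} give
\[
2\delta(r-\kappa+1)\le2\dim A_r\le\delta(r+1).
\]
This means $r+1\le2(n-1)(d-1)$, which is false for $r=2nd$.
\end{proof}

The method of \cite{llr} reads off the real radical from the kernel of a
moment matrix of maximal rank. We can now say at which order it succeeds.

\begin{cor}\label{radical}
Suppose that the real points are Zariski dense in every component of $V$ of
dimension at least two. This holds, for instance, if $\dim V\le1$. Let
$e\ge0$ and $t\ge e+5nd$. Among the positive functionals of order $t$ whose
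kernel contains all $f_i$, let $L$ have a kernel of least dimension. Then
\[
N(L)\cap\RR[\X]_e=\{g\in\RR[\X]_e\mid g=0\text{ on }V\cap\RR^n\}.
\]
\end{cor}

\begin{proof}
The inclusion $\supseteq$ is Theorem \ref{curves}. If some $g\in N(L)$ did not
vanish at a point $z\in V\cap\RR^n$, then adding the evaluation at $z$ to $L$
would produce a functional of the same kind with a smaller kernel.
\end{proof}

We do not know whether Theorem \ref{curves} holds, with an order polynomial in
$n$, $d$ and $\deg g$, for every $g$ that vanishes on $V\cap\RR^n$. What is
missing is a counterpart of Lemma \ref{quad} in higher dimension.

\end{document}
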